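# Logarithmically slow vanishing of enstrophy dissipation in unforced two-dimensional flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the worst-case enstrophy dissipation rate of the unforced two-dimensional Navier–Stokes equations with smooth data lies between two negative powers of $\log(1/\nu)$. In particular, it obeys no power law in the viscosity $\nu$. The same holds on every fixed time interval for a single initial vorticity in $H^s(\mathbb T^2)$, for each $0<s<1$, and this range is sharp. The construction also gives an initial vorticity in $\bigcap_{s<1}H^s(\mathbb R^2)$ for which the Euler equations instantly lose all Sobolev regularity of positive order.

## 1. Introduction

We consider
$$\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad \omega(0)=\omega_0,\tag{1.1}$$
with $u=\nabla^\perp\Delta^{-1}\omega$. The domain is $\mathbb T^2$, with mean-zero vorticity, or $\mathbb R^2$, with finite energy. Put
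$$D_\nu(T;\omega_0)=\nu\int_0^T\|\nabla\omega\|_2^2\,dt,\qquad \chi_\nu(\omega_0)=\sup_{T>0}\frac{D_\nu(T;\omega_0)}{T},\qquad \Lambda=\log\frac1\nu .$$

Batchelor's theory of decaying two-dimensional turbulence [Ba] assumes that the enstrophy dissipation rate has a positive limit as $\nu\to0$. For finite enstrophy the limit is zero [LMN]. Tran and Dritschel [TD] argued for a logarithmic bound instead, and Dritschel, Tran and Scott [DTS] proposed the law $1/\Lambda$, supported by simulations. How slowly the dissipation can actually vanish is the question behind [JY] and [MYP]; see also [Pr, §3.2].

### Previous results

*Upper bounds.* Logarithmic upper bounds follow from the method of Crippa and De Lellis [CD]; see Bruè and Nguyen [BN]. For bounded vorticity with positive Besov regularity and fixed $T$, the dissipation is at most a power of $\nu$ [CDE].

*Lower bounds.* Jeong and Yoneda [JY] found data bounded in $H^1$ with $D_\nu(T)\gtrsim\nu\Lambda^{c}$ along a sequence of viscosities. Shear mixing acts at algebraic rates, such as the rate $\nu^{1/3}$ near Couette flow [BMV]. Dissipation on logarithmic time scales is known for passive scalars in randomly forced or prescribed flows [BBP, ELM]. For the unforced equation (1.1), with data bounded in a Sobolev space of positive order, I know of no earlier lower bound that decays more slowly than every power of $\nu$.

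*Loss of regularity for Euler.* Córdoba, Martínez-Zoroa and Ożański [CMO] constructed vorticities in $H^s(\mathbb R^2)$, $0<s<1$, that instantly leave $H^\sigma$ for $\sigma>s(2-s)/(2-s^2)$. Loss of all positive regularity was known for the linear transport equation [ACM]. Recent fast-growth results for smooth solutions, such as [CZ], concern $\|\nabla\omega\|_\infty$, which does not measure how much enstrophy reaches small scales.

### New results

Below, $C$ is an absolute constant.

**Theorem 1 (smooth data).**

(a) For every integer $k\ge1$ and all sufficiently small $\nu$,
$$\Lambda^{-Ck}\le\sup_{\|\omega_0\|_{H^k(\mathbb T^2)}\le1}\chi_\nu(\omega_0)\le C\Lambda^{-1}.$$
The lower bound is achieved with smooth data and $T\le\Lambda^{Ck}$.

(b) There is a single divergence-free $u_0\in H^\infty(\mathbb R^2)=\bigcap_kH^k$ such that, for all sufficiently small $\nu$,
$$\Lambda^{-C}\le\chi_\nu(\omega_0)\le C(\omega_0)\Lambda^{-1}.$$
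Such data are dense among the divergence-free fields in $H^\infty$.

(c) For small $\nu$, the infimum of $\|\omega_0\|_{H^1(\mathbb T^2)}$ over data with $D_\nu(1;\omega_0)\ge1$ lies between $C^{-1}\Lambda^{1/3}$ and $\Lambda^C$.

For the heat equation, the infimum in (c) is of order $\nu^{-1/2}$.

**Theorem 2 (fixed datum and fixed time).** For every $0<s<1$ there is $\omega_0\in H^s(\mathbb T^2)$ such that, for every $T>0$ and all sufficiently small $\nu$,
$$\Lambda^{-C/(1-s)}\le D_\nu(T;\omega_0)\le C(\omega_0,s,T)\,\Lambda^{-2s/(1-s)}.$$

The upper bound holds for every $H^s$ datum, so no such lower bound is possible in $H^1$. The theorem also rules out any algebraic rate in the inviscid limit for $H^s$ data. Indeed, if $\omega^0$ is an enstrophy-conserving Euler solution with the same datum, then $\|\omega(T)-\omega^0(T)\|_2\ge D_\nu(T)/\|\omega_0\|_2$.

Call a weak solution on $\mathbb R^2$ *admissible* if its velocity is weakly continuous in $H^1$ and $\|u(t)\|_{H^1}\le\|u_0\|_{H^1}$. Admissible Euler solutions exist for every divergence-free $u_0\in H^1$, by compactness.

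**Theorem 3 (total loss of regularity).** There is a divergence-free $u_0\in H^1(\mathbb R^2)$ with $\omega_0\in C^\infty\cap L^1\cap\bigcap_{s<1}H^s$ such that every admissible Euler solution with this datum satisfies
$$\omega(t)\notin H^\sigma(\mathbb R^2)\qquad\text{for all }t>0\text{ and all }\sigma>0.$$

The exponents in the lower bounds are large and have not been optimized. I do not obtain the exponent $1$ proposed in [DTS], a single smooth datum on the torus, or the exact rate for $H^1$ data at fixed time.

### The mechanism

We need a free flow that stretches and folds vorticity $N\approx\Lambda$ times, at a cost only polynomial in $N$.

Take a stable circular vortex of radius $R=N^{1000}$ and put a packet of small Kelvin waves on its edge. Just outside the vortex is a critical layer, where particles move at the phase speed. The group speed is different, so these particles meet the packet periodically and receive a kick each time. Their motion approximates the standard map with parameter $N^4$, and most orbits are hyperbolic for $N$ steps. This hyperbolicity survives velocity perturbations that are *polynomially* small in $H^1$. It therefore survives the feedback of a polynomially small amount of vorticity in the layer, even though that vorticity reaches exponentially small scales.

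Several ingredients have earlier sources:

- Chaotic mixing by modulated waves and in critical layers was studied by Pierrehumbert [Pi] and by Ngan and Shepherd [NS].
- The cone argument is the usual one for the large-parameter standard map [Ch, BXY].
- The weighted enstrophy in §3 is a regularized form of Arnold's functional [Ar].
- The use of maximal functions along trajectories comes from [CD].
- The variance identity in §5 is the fluctuation–dissipation relation of [DE].
- Placing pieces far apart is a device used in [BL, CMO, CZ].

### Conventions

Throughout, $N$ is a sufficiently large even integer, and
$$R=N^{1000},\qquad \varepsilon=1/R.$$
Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are independent of $N$, $\nu$ and the domain. On the plane, smooth solutions are understood to lie in $H^\infty$. We write $B_\rho$ for the ball of radius $\rho$ about the origin, and
$$[v]_\rho=\|v\|_{L^\infty(B_\rho)}+\|\nabla v\|_{L^2(B_\rho)}.$$

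The construction takes place on $\mathbb D=\mathbb R^2$ or $\mathbb D=(\mathbb R/L\mathbb Z)^2$ with $L\ge R^8$. Let $K_{\mathbb D}$ be the Biot–Savart kernel, and let $K(x)=x^\perp/(2\pi|x|^2)$. We use the standard bounds
$$|K_{\mathbb D}|\lesssim|x|^{-1},\qquad|\nabla K_{\mathbb D}|\lesssim|x|^{-2},\qquad\|\nabla(K_{\mathbb D}*f)\|_2\le\|f\|_2.\tag{1.2}$$
On the torus, $K_{\mathbb D}-K$ is smooth and odd near $0$. By scaling,
$$|K_{\mathbb D}-K|\lesssim|x|L^{-2},\qquad|\nabla(K_{\mathbb D}-K)|\lesssim L^{-2}\qquad(|x|\le L/4).\tag{1.3}$$
For smooth $f$, with $M$ the Hardy–Littlewood maximal operator,
$$|f(x)-f(y)|\lesssim|x-y|\,\big(M|\nabla f|(x)+M|\nabla f|(y)\big).\tag{1.4}$$

## 2. The vortex and its waves

### 2.1 Kelvin waves

Let $\theta$ be the polar angle and set
$$p=\frac{|x|^2-R^2}{2R}.$$
Then $\nabla p=\varepsilon x$ and $dx=R\,dp\,d\theta$. For any stream function $\psi$,
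$$\nabla^\perp\psi\cdot\nabla p=-\varepsilon\partial_\theta\psi,\qquad\nabla^\perp\psi\cdot\nabla\theta=\varepsilon\partial_p\psi.\tag{2.1}$$

Let $q_0$ be the eighth power of a smooth even function supported in $(-1,1)$, normalized by $\int q_0=2$. Put $q(p)=\ell^{-1}q_0(p/\ell)$, where $\ell$ is an absolute constant fixed in Lemma 4. Then $q\ge0$ and $|q'|\lesssim q^{7/8}$.

The background vortex is $\bar\omega=\int_p^\infty q$. Its velocity on the plane is
$$\bar u=(1-\varepsilon U(p))\,x^\perp,\qquad U(p)=\frac1{1+2\varepsilon p}\int_{-\infty}^p(p-p')q(p')\,dp'.$$
For $p\ge\ell$ we have $U(p)=2p/(1+2\varepsilon p)$.

Let $m\geq1$ be an integer, $\kappa=\varepsilon m$, and $\Theta=m(\theta-t)+\kappa ct$. The Green function of $\Delta$ in the $m$th angular mode shows that the vorticity $q(p)\xi(p)\cos\Theta$ has stream function $-\phi(p)\cos\Theta$, where
$$\phi(p)=\frac1{2\kappa}\int e^{-\kappa|Y(p)-Y(p')|}q(p')\xi(p')\,dp',\qquad Y(p)=\frac{\log(1+2\varepsilon p)}{2\varepsilon}.\tag{2.2}$$
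By (2.1), this wave solves the Euler equation linearized at $\bar\omega$ if
$$(c-U)\xi=\phi\quad\text{on }[-\ell,\ell].\tag{2.3}$$

**Lemma 4.** One can fix $0<\ell<1/100$ so that, for $|\kappa-1|\le\ell$ and $0<\varepsilon\le\ell$, equations (2.2)–(2.3) have a real solution with the following uniform bounds:

1. $|c-1|\le\frac1{10}$, $|\partial_\kappa c+1|\le\frac1{10}$, and $|\partial_\kappa^2c|\lesssim1$.
2. Each $p$-derivative of $\xi$ and $\phi$ is bounded on $[-\ell,\ell]$.
3. For $p\ge\ell$, $\phi=\gamma e^{-\kappa Y(p)}$, where $\gamma\asymp1$ and $|\partial_\kappa\gamma|\lesssim1$.

*Proof.* With $f(s)=\xi(\ell s)$, the problem is $\mathcal Lf=cf$ in $C([-1,1])$, where
$$\mathcal Lf(s)=\frac{\ell f(s)}{1+2\varepsilon\ell s}\int_{-1}^s(s-s')q_0(s')\,ds'+\frac1{2\kappa}\int_{-1}^1e^{-\kappa\,\mathrm{sgn}(s-s')(Y(\ell s)-Y(\ell s'))}q_0(s')f(s')\,ds'.$$
This bounded operator depends analytically on $(\kappa,\varepsilon,\ell)$ near $(1,0,0)$. At $\ell=0$ it is $1/\kappa$ times a rank-one projection onto the constants. Thus $1/\kappa$ is a simple isolated eigenvalue.

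The implicit function theorem gives a real analytic eigenpair $(c,f)$ with $\int q_0f=2$, equal to $(1/\kappa,1)$ at $\ell=0$. For small $\ell$ this proves 1 and gives $\frac12\le\xi\le2$. Then 3 follows from (2.2). Finally, $c-U\ge\frac12$ on $[-\ell,\ell]$, so 2 follows by iterating
$$(\partial_Y^2-\kappa^2)\phi=-(1+2\varepsilon p)q\xi,\qquad \xi=\phi/(c-U).\qquad\square$$

For $|n|<N^{24}$, let $c_n,\xi_n,\phi_n,\Theta_n$ correspond to $m=R+2n$, so that $\kappa_n=1+2\varepsilon n$. Define the critical level $p_*\in[0.4,0.6]$ by $U(p_*)=c_0$. Put
$$\alpha=-\pi^{-1}\partial_\kappa c\,|_{\kappa=1}\asymp1,\qquad\beta=U'(p_*)/\alpha\asymp1.$$
We use the coordinates
$$\tau=\alpha\varepsilon t,\qquad\vartheta=R(\theta-t)+c_0t,\qquad P=-\beta R(p-p_*).$$
Let $T_N=N/(\alpha\varepsilon)\le R^2$. Let $I_N$ be the interval of times $t$ for which $N-\frac12\le\tau\le N-\frac14$. Its length is at least $1$.

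### 2.2 The wave packet

With $J=N^{24}$, take the scaled Fejér kernel
$$\Phi(\tau)=\frac{N^4}{J}\Big(\frac{\sin\pi J\tau}{\sin\pi\tau}\Big)^2=\sum_{|n|<J}\Phi_ne^{2\pi in\tau},\qquad\Phi_n=N^4\Big(1-\frac{|n|}J\Big).$$
With $\eta=N^{-10}$, it satisfies
$$\sum\Phi_n=N^{28},\qquad\int_0^1\Phi=N^4,\qquad\int_\eta^{1-\eta}\Phi\lesssim N^{-10}.\tag{2.4}$$
Define
$$\omega_1=\frac{\alpha\varepsilon^2}{\beta\phi_0(p_*)}\sum_n\Phi_n\,q\,\xi_n\cos\Theta_n,\qquad u_1=K*\omega_1=\nabla^\perp\psi_1,$$
and put $\tilde\omega=\bar\omega+\omega_1$ and $\tilde u=\bar u+u_1$. Since $\omega_1$ solves the linearized equation,
$$\partial_t\tilde\omega+\tilde u\cdot\nabla\tilde\omega=u_1\cdot\nabla\omega_1.\tag{2.5}$$
The gradient of $\tilde\omega$ is supported in the annulus $\mathcal A=\{|p|\le\ell\}$, which has area $O(R)$. On $\mathcal A$, Lemma 4 gives
$$|u_1|\lesssim N^{28}\varepsilon^2,\qquad|\nabla\omega_1|\lesssim N^{28}\varepsilon^2q^{1/2}.\tag{2.6}$$
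Also $\|\tilde\omega\|_{C^k}\le C_k$ and $\|\tilde\omega\|_{H^k}\le C_kR$.

Consider the rectangles
$$S=\{|\vartheta|\le\varepsilon^{-1/2},\ |P|\le N^5\},\qquad Z=5S.$$
At each time, the coordinate map $\Xi_\tau:(\vartheta,P)\mapsto x$ embeds $Z$ in $\{\frac14<p<1\}$. It has Lipschitz constant $O(1)$ and multiplies area by exactly $\varepsilon/\beta$.

**Lemma 5.** For $0\le\tau\le N$, trajectories of $\tilde u$ in $Z$ satisfy
$$\frac d{d\tau}(\vartheta,P)=\big(P,\ \Phi(\tau)\sin\vartheta\big)+F_0(\tau,\vartheta,P),\qquad\|F_0(\tau)\|_{C^1(Z)}\le\varepsilon^{0.4}.$$

*Proof.* By (2.1),
$$\frac{d\vartheta}{d\tau}=\frac{c_0-U(p)+\partial_p\psi_1}{\alpha\varepsilon},\qquad\frac{dP}{d\tau}=\sum_n\Phi_n\frac{\kappa_n\phi_n(p)}{\phi_0(p_*)}\sin\Theta_n.$$
All errors below are measured in $C^1(Z)$. Since $p-p_*=-\varepsilon P/\beta$, Taylor's formula shows that the first expression is $P+O(\varepsilon N^{28})$.

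In the second expression, $\kappa_n\phi_n(p)/\phi_0(p_*)=1+O(\varepsilon N^{24})$ by Lemma 4. The definition of $\alpha$ gives
$$\Theta_n=\kappa_n\vartheta+\kappa_n(c_n-c_0)t=\vartheta-2\pi n\tau+O(\varepsilon^{1/2}N^{24})+O(\varepsilon N^{49}).$$
Since $\Phi_n=\Phi_{-n}$, we have $\sum\Phi_n\sin(\vartheta-2\pi n\tau)=\Phi(\tau)\sin\vartheta$. The total error is $O(\varepsilon^{1/2}N^{52})=O(\varepsilon^{0.448})$. $\square$

### 2.3 The initial datum

Fix a smooth $0\le\zeta\le1$ that equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. Set
$$\omega^N=\tilde\omega(0)+\varepsilon^5p\,\zeta(p)-\gamma_N\,\zeta(|x|/R^7),$$
where the constant $\gamma_N=O(R^{-12})$ makes the integral zero. The second term is the vorticity that will be mixed.

The function $\omega^N$ is smooth, even under $x\mapsto-x$, supported in $B_{2R^7}$, and constant on $B_1$. Moreover,
$$\|\omega^N\|_{C^k}\le C_k,\quad\|\omega^N\|_{H^k}\le C_kR,\quad\|\omega^N\|_1\lesssim R^2,\quad\|K*\omega^N\|_2\lesssim R^8.\tag{2.7}$$
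The last bound follows from the zero mean and the Poincaré inequality on $B_{2R^7}$. Finally, $f_0=\omega^N$ has the property
$$f_0-\varepsilon^5p\ \text{ is constant on }\{\tfrac14\le p\le1\}.\tag{2.8}$$

## 3. Stability of the waves

The following estimate uses no derivative of the true vorticity. This matters because those derivatives become exponentially large.

**Lemma 6.** Let $0\le\nu\le\varepsilon^{10}$, and let $u$ be a smooth divergence-free field on $[0,T_N]\times\mathbb D$. Let $\omega$ solve the linear equation (1.1) with this $u$ and with datum $\omega^N$. Suppose that $[u-K_{\mathbb D}*\omega]_{4R}\le\varepsilon^{10}$ on $[0,T_N]$. Then
$$[u-\tilde u]_{4R}\le\varepsilon^{2.44}\quad\text{on }[0,T_N].\tag{3.1}$$

In particular, (3.1) holds for the Euler or Navier–Stokes solution with datum $\omega^N$.

*Proof.* Put $w=\omega-\tilde\omega$ on $\mathbb D$ and $v=u-\tilde u$ on $B_{4R}$. The hypothesis and (1.3) give
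$$[v-K_{\mathbb D}*w]_{4R}\lesssim\varepsilon^{10}.$$
Lebesgue norms of $\omega$ do not increase, so $\|w\|_\infty\lesssim1$ and $\|w\|_1\lesssim R^2$. Splitting the kernel at the radii $R^{-12}$ and $R^{12}$ gives
$$\|K_{\mathbb D}*f\|_\infty\lesssim\sqrt{\log R}\,\|f\|_2+\varepsilon^{10}\qquad\text{whenever }|f|\le|w|.\tag{3.2}$$

Define
$$g=\frac1{q(p)+\varepsilon^4},\qquad\mathcal E^2=\int_{\mathbb D}gw^2.$$
Then $1\lesssim g\le\varepsilon^{-4}$, and $g=\varepsilon^{-4}$ outside $\mathcal A$. The bound $|q'|\lesssim q^{7/8}$ gives $|\nabla g|\lesssim\varepsilon^{-1/2}g$. We also have
$$\mathcal E(0)\lesssim\varepsilon^{5/2},\qquad\|w\|_{L^2(\mathcal A^c)}\le\varepsilon^2\mathcal E,\qquad[v]_{4R}\lesssim\sqrt{\log R}\,\mathcal E+\varepsilon^{10}.\tag{3.3}$$

Work on the maximal interval where $\mathcal E\le\varepsilon^{9/4}$. There $|v|\le\varepsilon^2$ on $\mathcal A$. By (2.5),
$$\partial_tw+u\cdot\nabla w-\nu\Delta w=q\,v\cdot\nabla p-(v+u_1)\cdot\nabla\omega_1+\nu\Delta\tilde\omega.$$
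The right side is supported in $\mathcal A$. Multiply the equation by $gw$ and integrate.

Since $\bar u\cdot\nabla g=0$, the transport term contributes
$$\tfrac12\int w^2(u_1+v)\cdot\nabla g\lesssim N^{28}\varepsilon^{3/2}\mathcal E^2.$$
The viscous terms satisfy
$$\nu\int gw\Delta w\le\frac\nu4\int\frac{|\nabla g|^2}{g}w^2\lesssim\varepsilon^9\mathcal E^2,\qquad\nu\int gw\Delta\tilde\omega\lesssim\varepsilon^{15/2}\mathcal E.$$
By (2.6) and $gq\le1$,
$$\Big|\int gw\,(v+u_1)\cdot\nabla\omega_1\Big|\lesssim N^{56}\varepsilon^4|\mathcal A|^{1/2}\mathcal E\lesssim N^{56}\varepsilon^{7/2}\mathcal E.$$

The remaining term is
$$\int gq\,w\,v\cdot\nabla p=\int_{\mathcal A}w\,v\cdot\nabla p-\varepsilon^4\int_{\mathcal A}gw\,v\cdot\nabla p.$$
Its second part is $O(\varepsilon^{7/2}\mathcal E)$, because $g^{1/2}\le\varepsilon^{-2}$ and $|v|\le\varepsilon^2$. In the first part, write $v=K*(1_{\mathcal A}w)+v'$. By (1.3), (3.2) and (3.3), on $\mathcal A$ we have
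$$|v'|\lesssim\sqrt{\log R}\,\varepsilon^2\mathcal E+\varepsilon^{10}\lesssim\varepsilon^4.$$
Thus $v'$ also contributes $O(\varepsilon^{7/2}\mathcal E)$. What is left vanishes by symmetrization:
$$\int_{\mathcal A}w\,x\cdot K*(1_{\mathcal A}w)\,dx=\tfrac12\iint_{\mathcal A\times\mathcal A}w(x)w(y)\,(x-y)\cdot K(x-y)\,dx\,dy=0.$$

Altogether, $\frac d{dt}\mathcal E^2\lesssim N^{56}\varepsilon^{7/2}\mathcal E$. Since $T_N\lesssim N/\varepsilon$, it follows that
$$\mathcal E\lesssim N^{57}\varepsilon^{5/2}=\varepsilon^{2.443}.$$
This improves the assumed bound, so it holds on all of $[0,T_N]$. Now (3.3) gives (3.1). $\square$

## 4. Every nearby flow creates exponentially small scales

**Lemma 7.** Let $b$ be a divergence-free field on $[0,T_N]\times\mathbb D$, continuous in time and smooth in space with bounded derivatives. Suppose that $[b-\tilde u]_{3R}\le\varepsilon^{2.4}$ at all times. Let $f$ solve $\partial_tf+b\cdot\nabla f=0$ with a datum satisfying (2.8). Then for every $t_*\in I_N$ there is $h\in\mathbb R^2$ with
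$$|h|\le N^{-N},\qquad\|f(t_*,\cdot+h)-f(t_*)\|_2\ge\varepsilon^8.$$

*Proof.* Put $\tau_*=\alpha\varepsilon t_*$ and $z=(\vartheta,P)$. Until the last paragraph, areas are measured in the $z$ coordinates. The flow preserves them.

**Step 1: the equation of motion.** The field $v=b-\tilde u$ adds the term
$$\Big(\frac{v\cdot R\nabla\theta}{\alpha\varepsilon},\ -\frac{\beta\,v\cdot\nabla p}{\alpha\varepsilon^2}\Big)$$
to the equation in Lemma 5. The vectors $R\nabla\theta$ and $\nabla p$ are uniformly bounded and Lipschitz as functions on $Z$.

Let $\hat v=\zeta(2|x|/(3R))\,v$, so that $\|\nabla\hat v\|_{L^2(\mathbb R^2)}\lesssim\varepsilon^{2.4}$. Set $G_\tau=\varepsilon^{-2}(M|\nabla\hat v|)\circ\Xi_\tau$. The maximal theorem gives
$$\int_ZG_\tau^2\,dz\lesssim\varepsilon^{-4}\varepsilon^{-1}\varepsilon^{4.8}\le\varepsilon^{0.3}|S|.\tag{4.1}$$
By Lemma 5 and (1.4), trajectories of $b$ in $Z$ obey $z'=(P,\Phi\sin\vartheta)+F(\tau,z)$, where
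$$|F|\lesssim\varepsilon^{0.4},\qquad|F(\tau,z)-F(\tau,\tilde z)|\lesssim|z-\tilde z|\big(\varepsilon^{0.4}+G_\tau(z)+G_\tau(\tilde z)\big).\tag{4.2}$$

We follow trajectories backward from $\tau_*$. Since $\int_0^N\Phi=N^5$, a trajectory that lies in $2S$ at time $\tau_*$ satisfies $|P|\le4N^5$ and $|\vartheta|\le3\varepsilon^{-1/2}$ on $[0,\tau_*]$. In particular, it stays in $Z$.

**Step 2: good points.** Let $\mathbf e$ be the outward radial unit vector at $\Xi_{\tau_*}(0)$. Let $\mathcal H$ be the set of integer powers of $2$ in $[N^{-5N},N^{-N}]$. It has at most $N^2$ elements. For $z_*\in S$ and $\delta\in\mathcal H$, put
$$z_*^\delta=\Xi_{\tau_*}^{-1}\big(\Xi_{\tau_*}(z_*)+\delta\mathbf e\big)\in2S.$$
The map $z_*\mapsto z_*^\delta$ preserves area. Let $z(\tau)$ and $z^\delta(\tau)$ be the trajectories through these two points at time $\tau_*$. Call $z_*$ *good* if both of the following hold:

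- $|\cos\vartheta(j)|\ge2N^{-2}$ for $j=0,\dots,N-1$.
- $\int_0^{\tau_*}\big(G_\tau(z(\tau))+G_\tau(z^\delta(\tau))\big)\,d\tau\le N^{-10}$ for every $\delta\in\mathcal H$.

By area preservation, the first condition fails on a set of area $O(N\cdot N^{-2}|S|)$. By (4.1) and Chebyshev's inequality, the second fails on a set of area $O(N^2\cdot N^{22}\varepsilon^{0.3}|S|)$. So at least half of $S$ is good.

**Step 3: one flight and one kick.** Fix a good point. Put $\tau_0=0$, $\tau_j=j-\eta$ for $1\le j<N$, and $\tau_N=\tau_*$. Going backward, the interval $[\tau_j,\tau_{j+1}]$ consists of a *flight* $[j+\eta,\tau_{j+1}]$, of length $l_j\in[\frac13,1]$, followed by a *kick* $[\tau_j,j+\eta]$.

During a kick, $\vartheta$ changes by $O(N^{-5})$. Hence $\cos\vartheta$ keeps its sign and has modulus at least $N^{-2}$. By (2.4),
$$\lambda_j:=\int_{\tau_j}^{j+\eta}\Phi\cos\vartheta\,d\tau\qquad\text{satisfies}\qquad N^2/3\le|\lambda_j|\le N^4.$$
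These numbers do not depend on $\delta$.

For $\delta\in\mathcal H$, let $d=(d_1,d_2)=(\vartheta^\delta-\vartheta,\ P-P^\delta)$. Then $-d'=(V+Q)d$, where
$$V=\begin{pmatrix}0&1\\0&0\end{pmatrix}\text{ on flights},\qquad V=\begin{pmatrix}0&0\\\Phi\cos\vartheta&0\end{pmatrix}\text{ on kicks},$$
and, by (4.2),
$$|Q|\lesssim1_{\rm kick}+\Phi\,1_{\rm flight}+\Phi|d|+\varepsilon^{0.4}+G_\tau(z)+G_\tau(z^\delta).$$
As long as
$$|d|\le N^{-14},\tag{4.3}$$
the integral of $|Q|$ over $[\tau_j,\tau_{j+1}]$ is $O(N^{-10})$. Within this interval the propagators of $V$ have norm $O(N^4)$. Duhamel's formula therefore gives
$$|d(\tau)|\lesssim N^4|d(\tau_{j+1})|\quad(\tau_j\le\tau\le\tau_{j+1}),\qquad|d(\tau_j)-\mathsf M_jd(\tau_{j+1})|\lesssim N^{-2}|d(\tau_{j+1})|,\tag{4.4}$$
where
$$\mathsf M_jd=\big(d_1+l_jd_2,\ \ d_2+\lambda_j(d_1+l_jd_2)\big).$$

Suppose that the cone condition $|d_1|\le|d_2|/N$ holds at $\tau_{j+1}$. Then (4.4) implies
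$$d_2(\tau_j)=l_j\lambda_j\,d_2(\tau_{j+1})\big(1+O(N^{-1})\big),\qquad|d_1(\tau_j)|\lesssim|d_2(\tau_{j+1})|.\tag{4.5}$$
Since $l_j|\lambda_j|\ge N^2/9$, the cone condition holds again at $\tau_j$.

**Step 4: choosing the displacement.** The angle between $\mathbf e$ and $\Xi_{\tau_*}(z_*)$ is at most $\varepsilon^{1/2}$. Thus $|d_1(\tau_*)|\lesssim\delta$ and $|d_2(\tau_*)|\asymp R\delta$, and the cone condition holds at $\tau_*$.

The product $\Pi=\prod_{j=0}^{N-1}l_j|\lambda_j|$ lies between $(N^2/9)^N$ and $N^{4N}$. So we can choose $\delta=\delta(z_*)\in\mathcal H$ with
$$\varepsilon^2\le\delta\Pi<2\varepsilon^2.$$
All partial products are at most $\Pi$, and a product of at most $N$ factors $1+O(1/N)$ is comparable to $1$. Hence, as long as (4.3) holds, (4.4) and (4.5) give
$$|d|\lesssim N^4R\delta\Pi\lesssim N^4\varepsilon.$$
This improves (4.3), which therefore holds down to $\tau=0$. Multiplying the relations (4.5) gives $|d_2(0)|\asymp\varepsilon$.

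At time zero, the values of $p$ on the two trajectories thus differ by an amount comparable to $\varepsilon^2$. By (2.8),
$$|f(t_*,x+\delta\mathbf e)-f(t_*,x)|\asymp\varepsilon^7\qquad\text{at }x=\Xi_{\tau_*}(z_*).$$

Some single value of $\delta$ is chosen on a subset of $S$ of area at least $|S|/(2N^2)$. The image of this subset has physical area at least $\varepsilon^{1/2}$. For $h=\delta\mathbf e$, the $L^2$ norm in the lemma is therefore $\gtrsim\varepsilon^{7+1/4}$, and so is at least $\varepsilon^8$. $\square$

## 5. Dissipation

Let $\omega$ be a smooth solution of the linear equation (1.1), with $u$ smooth and divergence-free. Let $y_t=\sqrt{2\nu}\,W_t$, where $W$ is a planar Brownian motion. For each path, solve
$$\partial_tf+u(t,x+y_t)\cdot\nabla f=0,\qquad f(0)=\omega_0,\tag{5.1}$$
and put $\hat\omega(t,x)=f(t,x-y_t)$. Itô's formula gives
$$d\hat\omega=(-u\cdot\nabla\hat\omega+\nu\Delta\hat\omega)\,dt-\nabla\hat\omega\cdot dy_t,$$
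so $\mathbb E\hat\omega=\omega$. Since $\|\hat\omega(t)\|_2=\|\omega_0\|_2$ for every path,
$$\mathbb E\|\hat\omega(t)-\omega(t)\|_2^2=\|\omega_0\|_2^2-\|\omega(t)\|_2^2=2\nu\int_0^t\|\nabla\omega\|_2^2.\tag{5.2}$$

**Lemma 8.** Let $N^{-2N}\le\nu\le\varepsilon^{10}$. If $u$ satisfies (3.1) and $\omega_0$ satisfies (2.8), then
$$D:=\nu\int_0^{T_N}\|\nabla\omega\|_2^2\,dt\ge\varepsilon^{17}.$$

*Proof.* Since $|I_N|\ge1$, there is $t_*\in I_N$ with $\|\nabla\omega(t_*)\|_2^2\le D/\nu$. By (5.2), with probability at least $\frac12$,
$$\|\hat\omega(t_*)-\omega(t_*)\|_2\le2\sqrt D.$$
By Doob's inequality, $\sup_{t\le T_N}|y_t|\le\varepsilon^4$ outside an event of probability $O(\nu T_N\varepsilon^{-8})=O(N\varepsilon)$. Fix a path with both properties.

For this path,
$$[\tilde u(\cdot+y_t)-\tilde u]_{3R}\lesssim|y_t|\,\|\tilde\omega\|_{H^2}\lesssim\varepsilon^3.$$
Together with (3.1), this shows that Lemma 7 applies to (5.1). The function $\hat\omega(t_*)$ is a translate of $f(t_*)$. With $h$ from Lemma 7, we obtain
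$$\varepsilon^8\le\|\hat\omega(t_*,\cdot+h)-\hat\omega(t_*)\|_2\le4\sqrt D+N^{-N}\sqrt{D/\nu}\le5\sqrt D.\qquad\square$$

The upper bound is essentially known [CD, BN]. We prove the form that we need.

**Proposition 9.** Let $0<s\le1$, $2<r<\infty$ and $0<\nu<1$. Navier–Stokes solutions on $\mathbb T^2$ or $\mathbb R^2$ satisfy
$$D_\nu(T;\omega_0)\le C(\sqrt\nu\,T)^s\|\omega_0\|_{H^s}^2+C_r\|\omega_0\|_r^2\Big(\frac{T\|\omega_0\|_r}{\Lambda}\Big)^{r-2}.$$

*Proof.* By approximation we may assume that $\omega_0$ is smooth. We have $\hat\omega(T)=\omega_0\circ X_0$, where the area-preserving maps $X_t$ solve
$$X_t(x)=x-\int_t^Tu(t',X_{t'}(x))\,dt'+y_t-y_T.$$
Let $X'$ be an independent copy. By (5.2),
$$4D_\nu=\mathbb E\int|\omega_0(X_0)-\omega_0(X_0')|^2\,dx.$$

By (1.4) and Gronwall's inequality, $|X_0-X_0'|\le y^*e^{\Gamma(x)}$, where
$$y^*=2\sup_{t\le T}|y_t-y'_t|,\qquad\Gamma=C\int_0^T\big(M|\nabla u|(t,X_t)+M|\nabla u|(t,X'_t)\big)\,dt.$$
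Here $\mathbb E(y^*)^2\lesssim\nu T$. For every pair of paths, the maximal and Calderón–Zygmund inequalities give $\|\Gamma\|_r\le C_rT\|\omega_0\|_r$.

The set $\{\Gamma>\Lambda/4\}$ thus has area at most $(C_rT\|\omega_0\|_r/\Lambda)^r$. By Hölder's inequality, it contributes the second term of the claimed bound.

On the complement, $|X_0-X_0'|\le\delta:=y^*\nu^{-1/4}$. Split $\omega_0$ at frequency $1/\delta$. Use (1.4) for the low frequencies and the $L^2$ bound for the high frequencies. The contribution is at most $C\delta^{2s}\|\omega_0\|_{H^s}^2$, and $\mathbb E\delta^{2s}\lesssim(\sqrt\nu\,T)^s$. $\square$

Taking $s=1$ and $r=3$ gives
$$\chi_\nu(\omega_0)\lesssim\sqrt\nu\,\|\omega_0\|_{H^1}^2+\Lambda^{-1}\|\omega_0\|_{H^1}^3.$$
This proves the upper bounds in Theorem 1(a) and (b), and the bound $C^{-1}\Lambda^{1/3}$ in (c). Taking $r=2/(1-s)$ and using $H^s\subset L^r$ proves the upper bound in Theorem 2.

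## 6. Lower bounds on the torus

If $\omega$ is a solution with viscosity $\nu'$, then $A\omega(At,x/\rho)$ is a solution with viscosity $\nu=A\rho^2\nu'$ on the dilated domain. Moreover,
$$D_\nu\big(T/A;\,A\omega_0(\cdot/\rho)\big)=A^2\rho^2D_{\nu'}(T;\omega_0).\tag{6.1}$$
Lemmas 6 and 8 give
$$D_{\nu'}(R^2;\omega^N)\ge R^{-17}\qquad\text{for }N^{-2N}\le\nu'\le R^{-10}.\tag{6.2}$$

### Proof of Theorem 1(a) and (c)

Let $N$ be the least even integer with $N\ge\Lambda$, so that $e^{-N}\le\nu\le e^{2-N}$. Take $L=R^8$, $\rho=R^{-8}$, and $\omega_0=A\omega^N(\cdot/\rho)$ on $\mathbb T^2$. If $A$ is any fixed power of $R$, then $\nu'=\nu/(A\rho^2)$ lies in the range of (6.2) for small $\nu$. Therefore
$$D_\nu(R^2/A;\omega_0)\ge A^2R^{-33},\qquad\|\omega_0\|_{C^k}\le C_kAR^{8k}.$$
Since $R\asymp\Lambda^{1000}$, the choice $A=R^{-8k-1}$ proves (a), and $A=R^{17}$ proves (c). $\square$

### Proof of Theorem 2

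Let $\mu=72/(1-s)$, $N_i=2^{2^i}$ and $R_i=N_i^{1000}$, so that $R_{i+1}=R_i^2$. For a large $i_0$, define on $\mathbb T^2$
$$\omega_0(x)=\sum_{i\ge i_0}R_i^{24}\,\omega^{N_i}(R_i^\mu x).$$
By (2.7), the $i$th term has $H^s$ norm $O(R_i^{25-\mu(1-s)})=O(R_i^{-47})$. So the sum converges in $H^s$.

Given a small $\nu$, let $j$ be the least index with $N_j\ge\Lambda$. Write $N=N_j$ and $R=R_j$, and note that $N\le\Lambda^2$. For fixed $\nu>0$, the quantity $D_\nu(T;\omega_0)=\frac12(\|\omega_0\|_2^2-\|\omega(T)\|_2^2)$ depends continuously on $\omega_0\in L^2$. It therefore suffices to prove a uniform lower bound for the partial sums containing the $j$th term. These have smooth solutions.

Undo the scaling (6.1), with $A=R^{24}$ and $\rho=R^{-\mu}$. The torus now has side $L=R^\mu$, and the $j$th term is $\omega^N$. The viscosity is $\nu'=\nu R^{2\mu-24}$, which lies in $[N^{-2N},R^{-10}]$ for small $\nu$. The terms with $i<j$ are constant on $B_{R^{36}}$, and those with $i>j$ are supported in $B_1$. Hence the full datum satisfies (2.8).

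Write $\omega=\omega^<+\omega^=+\omega^>$. Each part solves the linear equation (1.1) with the full velocity $u$, starting from the terms with $i<j$, $i=j$ and $i>j$ respectively. Since $u$ is odd, each part is even. Their Lebesgue norms do not increase, so
$$\|\omega^<\|_\infty\lesssim R^{-12},\qquad\|\omega^>\|_r\lesssim\sum_{i>j}(R_i/R)^{24-2\mu/r}R_i^{2/r}\lesssim R^{-11}\quad(1\le r\le4).$$
By (1.2),
$$[K_{\mathbb D}*\omega^>]_{4R}\lesssim\|\omega^>\|_1+\|\omega^>\|_4\lesssim R^{-11}.$$

Split $\omega^<$ into its parts inside and outside $B_{8R}$. The velocity of the inner part has $[\,\cdot\,]_{4R}\lesssim R\|\omega^<\|_\infty$. The velocity of the outer part is odd, so it vanishes at the origin, and its gradient on $B_{4R}$ is $O(\|\omega^<\|_\infty\log L)$. Altogether,
$$[u-K_{\mathbb D}*\omega^=]_{4R}\le CR^{-11}\log L\le R^{-10}.$$

Lemma 6, applied to $\omega^=$, now gives (3.1). Lemma 8, applied to $\omega$, gives dissipation at least $R^{-17}$ by time $R^2$. Scaling back,
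$$D_\nu(R^{-22};\omega_0)\ge R^{31-2\mu}\ge\Lambda^{-4000\mu}.$$
Since $R^{-22}\le T$ for small $\nu$, the theorem follows. $\square$

## 7. Fixed data on the plane

**Lemma 10.** Let $v_j\in H^\infty(\mathbb R^2)$ be divergence-free fields with $\sum\|v_j\|_{H^1}<\infty$. To each $j$ attach at most one property of one of the following two kinds:

- $D_\nu(t_j)>a_j$ for all $\nu$ in a given compact subset of $(0,\infty)$.
- For $\nu=0$, $\|\omega(t)\|_{H^{\sigma_j}}>a_j$ for all $t$ in a given compact set.

Suppose that the smooth solutions with datum $v_j$ have the $j$th property. Then there are points $x_j$, at mutual distance at least $1$, such that all admissible solutions with datum $\sum_jv_j(\cdot-x_j)$ have all of the properties.

*Proof.* We claim that for each $j$ there is $\rho_j$ such that the $j$th property holds whenever $|x_i-x_j|\ge\rho_j$ for all $i\ne j$. The lemma follows by choosing the points successively with $|x_i-x_j|\ge\max(1,\rho_i,\rho_j)$.

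Suppose the claim fails. After translating, we obtain configurations with $x_j^n=0$ and $\inf_{i\ne j}|x_i^n|\to\infty$, and admissible solutions $u^n$ that violate the property. Passing to a subsequence, the viscosities and times at which it is violated converge. The data converge weakly in $H^1$ to $v_j$, because every other summand tends weakly to zero and the norms are summable.

The $u^n$ are bounded in $L^\infty_tH^1$. By the equation, $\partial_tu^n$ is bounded in $L^\infty_tH^{-1}$. A subsequence therefore converges, locally uniformly in time, weakly in $H^1$ and strongly in $L^2_{\rm loc}$. The limit $u$ is a weak solution in $L^\infty_tH^1$ with datum $v_j$.

Let $u^*$ be the smooth solution with this datum and the limiting viscosity. The regularity of $u$ justifies the energy estimate
$$\frac d{dt}\|u-u^*\|_2^2\le2\|\nabla u^*\|_\infty\|u-u^*\|_2^2,$$
so $u=u^*$. Both quantities in the lemma are weakly lower semicontinuous. Hence $u^*$ violates the $j$th property, a contradiction. $\square$

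### Proof of Theorem 1(b)

For even $N\ge N_0$, let $v_N=R^{-9}K*\omega^N$. By (2.7), $\|v_N\|_{H^k}\le C_k/R$, which is summable in $N$ for each $k$. By (6.1) and (6.2), the solutions with datum $v_N$ satisfy
$$D_\nu(R^{11})>R^{-36}\qquad\text{for }e^{-N}\le\nu\le e^{2-N}.$$
Lemma 10 gives one datum in $H^\infty$ with all these properties. The intervals cover all small $\nu$, and so $\chi_\nu\ge R^{-47}\ge\Lambda^{-C}$.

For density, add any divergence-free $H^\infty$ field as one more summand, left untranslated and with no property attached. Then let $N_0\to\infty$. $\square$

### Proof of Theorem 3

The ratio of the endpoints of $I_N$ is at least $1+1/(4N)$, and $\sum1/N$ diverges over the even integers. We can therefore choose $A_N>0$, for even $N\ge N_0$, so that consecutive intervals $I_N/A_N$ cover $[\frac12,2]$, then $[\frac13,3]$, and so on, with $I_N/A_N\subset[1/N,N]$. Every $t>0$ then lies in infinitely many of these intervals, and $1\le A_N\le R^2$.

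Let $v_N$ be the velocity with vorticity $A_N\omega^N(e^Nx)$. By (2.7), the $H^s$ norm of this vorticity is $O(R^3e^{-(1-s)N})$ for $0\le s<1$. These norms are summable in $N$. So are the $L^1$ norms of the vorticities and the norms $\|v_N\|_{H^1}$. The diameters of the vorticity supports tend to zero.

Apply Lemmas 6 and 7 with $\nu=0$ and $b=u$, and rescale. For every $t\in I_N/A_N$, the Euler solution with datum $v_N$ satisfies
$$\|\omega(t,\cdot+h)-\omega(t)\|_2\ge e^{-N}R^{-8}\qquad\text{for some }|h|\le N^{-N}.$$
For $0<\sigma\le1$, the left side is at most $2|h|^\sigma\|\omega(t)\|_{H^\sigma}$. With $\sigma_N=3/\log N$, we obtain
$$\|\omega(t)\|_{H^{\sigma_N}}\ge\tfrac12e^{2N}R^{-8}>e^N\qquad(t\in I_N/A_N).\tag{7.1}$$

Lemma 10 gives a datum for which every admissible Euler solution satisfies (7.1) for all even $N\ge N_0$. Its vorticity is a locally finite sum of smooth functions, and lies in $L^1$ and in every $H^s$ with $s<1$.

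Fix $t>0$ and $\sigma>0$. There are infinitely many $N$ with $t\in I_N/A_N$ and $\sigma_N\le\sigma$. Hence $\|\omega(t)\|_{H^\sigma}=\infty$. $\square$
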